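\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{\textbf{On the Optimal Debt Ceiling: Characterisation for Every Discount Rate and Smoothness of the Free Boundary}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

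\noindent\textbf{Abstract.} A government reduces its debt-to-GDP ratio at a proportional cost, while mean-reverting macroeconomic factors drive the growth rate of the ratio. For one factor and a large discount rate, Ferrari showed that the optimal policy is determined by a continuous free boundary, which he characterised through a nonlinear integral equation. We extend this characterisation to every positive discount rate and to any number of correlated Ornstein--Uhlenbeck factors, and we remove monotonicity from the uniqueness class. We also prove that the boundary is $C^\infty$ whenever the running cost is. This follows from a general theorem: in the obstacle problem for a Kolmogorov operator with smooth coefficients, in any dimension, the free boundary is $C^\infty$ near every regular point. The best previous results gave $C^{1,\alpha}$ regularity.

\smallskip
\noindent\textbf{MSC2020 subject classification}: 93E20, 60G40, 35R35, 35H10, 91B64.

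\section{Introduction}

The debt-to-GDP ratio of a country grows at the nominal interest rate less inflation and GDP growth. Since these rates fluctuate, the level of debt that a government should tolerate depends on the state of the economy. Ferrari \cite{F} studied this dependence in a singular stochastic control model in which inflation is an Ornstein--Uhlenbeck process and the other two rates are constant. His main result says that it is optimal to keep the ratio below an inflation-dependent ceiling. The ceiling is obtained by inverting a free boundary $\hat y$, which is the only continuous nondecreasing solution of an integral equation lying below an explicit curve. The proof needs a discount rate large enough to control the fourth moment of the uncontrolled debt. Models with a constant ceiling, with regime switching, and with partial observation are treated in \cite{CH}, \cite{FR} and \cite{CCF}, respectively.

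Theorem \ref{main} below strengthens the result of \cite{F} in four ways. It holds for every discount rate $\rho>0$, even when never intervening has infinite cost. It allows any number of correlated factors, so that all three rates may be random. It gives uniqueness without assuming monotonicity. Finally, it shows that $\hat y$ is locally Lipschitz if the marginal cost is, and $C^\infty$ if the cost is.

The last statement is the hardest. Debt carries no noise of its own, so the generator of the state is a degenerate operator of Kolmogorov type. Even with one factor it is forward parabolic on one side of the line where the growth rate of debt vanishes, and backward parabolic on the other. The classical regularity theory \cite{KN} does not apply where the free boundary meets this line. In a related control problem, smoothness is obtained in \cite{HJO} on the part of the boundary where the equation can be made uniformly parabolic.

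The free boundary theory for Kolmogorov operators is recent. For the model equation, Bowman \cite{B} proved that the free boundary is a H\"older graph near regular points, and Nystr\"om \cite{N} that it is $C^{1,\alpha}$ in the intrinsic sense, which does not imply Euclidean differentiability. Jeon, Kim and Oh \cite{JKO} obtained Euclidean $C^{1,\alpha}$ regularity for one diffusive variable under a cone condition, and left $C^\infty$ regularity open. Theorem \ref{local} gives $C^\infty$ regularity near every regular point, in all dimensions, for variable coefficients, and with no cone condition. We then show that all free boundary points of the debt problem are regular.

Several of our tools are borrowed. The passage from control to stopping is that of \cite{BK} and \cite{F}. Bounding the slope of a stopping boundary by comparing payoffs along an optimal stopping time is in the spirit of \cite{DS}, and the uniqueness proof adapts Peskir's argument \cite{P}. The use of a cone of monotonicity to identify blow-ups appears in \cite{JKO}, where the reduction to the elliptic problem in several variables is also suggested. Theorem \ref{local} is proved by improvement of flatness, as in \cite{DeS} and \cite{SY}, carried to arbitrary order by polynomial approximation, as in \cite{DSS}. We compare the solution directly with approximate solutions whose free boundaries are polynomial graphs. This avoids both the hodograph transform and boundary Harnack inequalities.

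Section \ref{model} presents the model and the main theorem. Section \ref{char} characterises the optimal policy, and Section \ref{smooth} proves smoothness. Section \ref{concl} discusses consequences and open points. Three auxiliary estimates are proved in Appendix \ref{app}.

\section{The Model and the Control Problem}\label{model}

Let $W$ be a $d$-dimensional Brownian motion with its augmented filtration. The factors $Y$ and the debt ratio $X^\nu$ satisfy
\[
dY_t=(a-\Theta Y_t)\,dt+\Sigma\,dW_t,\qquad dX^\nu_t=\beta(Y_t)X^\nu_t\,dt-d\nu_t,\qquad \beta(y):=m-c\cdot y,
\]
with $Y_0=y\in\R^d$ and $X^\nu_{0-}=x>0$. A control $\nu$ is admissible if it is adapted, nondecreasing and right-continuous, with $\nu_{0-}=0$ and $X^\nu\ge0$. The government minimises
\[
\mathcal J_{x,y}(\nu):=\E\Big[\int_0^\infty e^{-\rho t}C(X^\nu_t)\,dt+\kappa\int_{[0,\infty)}e^{-\rho t}\,d\nu_t\Big].
\]

\begin{assumption}\label{ass}
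(i) $\rho>0$, $\kappa>0$, $c\neq0$, $\Sigma$ is invertible, and the eigenvalues of $\Theta$ have positive real parts.

(ii) $C\in C^1([0,\infty))$ is strictly convex and nondecreasing, $C(0)=0$, and $K^{-1}x^{\gamma_1}-K\le C'(x)\le K(1+x^{\gamma_2})$ for some $K,\gamma_1,\gamma_2>0$.
\end{assumption}

The Markovian model of \cite{F} is the case $d=1$, $c=1$, and its costs satisfy (ii). There it is required, among other bounds, that $\rho>4(m-a/\Theta+2\Sigma^2/\Theta^2)$. Throughout, $K$ and $k$ denote large and small positive constants that may change from line to line.

Put $Z_t:=z+\int_0^t\beta(Y_s)ds$ and $\Xi:=(Z,Y)$, and write $\E_p$ for the expectation when $\Xi_0=p=(z,y)$. Replacing $y$ by $y+\xi$ changes $Z_t$ by $-\xi\cdot\phi(t)$, where $\phi(t):=\int_0^te^{-\Theta^\top s}c\,ds$. Even if the factors oscillate, some direction lowers the debt at all future times.

\begin{lemma}\label{direction}
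There are a unit vector $\ee$ and $k_0>0$ such that $c\cdot\ee>0$ and
\begin{equation}\label{phi}
k_0(t\wedge1)\le \ee\cdot\phi(t)\le|\phi(t)|\le k_0^{-1}(t\wedge1),\qquad t\ge0 .
\end{equation}
\end{lemma}
\begin{proof}
The matrix $M:=\int_0^\infty e^{-\Theta s}e^{-\Theta^\top s}ds$ is positive definite, and $\Theta M+M\Theta^\top=I$. For $c_t:=e^{-\Theta^\top t}c$ we have $\frac{d}{dt}(c_t\cdot Mc_t)=-|c_t|^2$ and $\Theta^\top\phi(t)=c-c_t$. Hence
\[
2\,\Theta Mc\cdot\phi(t)=c\cdot Mc-c_t\cdot Mc_t+(c-c_t)\cdot M(c-c_t)\ge\int_0^t|c_s|^2ds .
\]
Take $\ee=\Theta Mc/|\Theta Mc|$. The upper bound holds because $c_t$ decays exponentially, and differentiating at $t=0$ gives $c\cdot\ee>0$.
\end{proof}

We rotate the factors so that $\ee$ is the last coordinate vector, and write $y=(y',y_d)$. In the setting of \cite{F}, $\ee=1$ and $y'$ is absent. Define
\[
H(z,y):=e^z\big[\kappa(\rho-\beta(y))-C'(e^z)\big].
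\]
This function is strictly increasing in $y_d$ and vanishes at a single point $y_d=\vartheta(z,y')$. Let
\[
\mathcal M:=\{f:\R^d\to\R\text{ continuous},\ f\le\vartheta\},\qquad \mathcal D_f:=\{(z,y):y_d>f(z,y')\}.
\]

Set $\langle y\rangle:=2+|y|$. We call a function of $(z,y)$ \emph{tempered} if it is bounded by $K\langle y\rangle^n$ for some $K$ and $n$. Since $\sup_t\E_p\langle Y_t\rangle^n\le K\langle y\rangle^n$, the operator
\[
G\psi(p):=\E_p\int_0^\infty e^{-\rho t}\psi(\Xi_t)\,dt
\]
preserves temperedness for every $\rho>0$. By the lower bound on $C'$, the positive part $H^+$ is tempered. Thus $G(H\one_{\mathcal D_f})$ is well defined, with values in $[-\infty,\infty)$. Note also that $\Xi_t$ is a nondegenerate Gaussian vector for $t>0$, because $\Sigma$ is invertible and $c\ne0$.

\begin{theorem}\label{main}
Let Assumption \ref{ass} hold.
\begin{itemize}
\item[(i)] The integral equation
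\begin{equation}\label{IE}
\E_{(z,y',f(z,y'))}\int_0^\infty e^{-\rho t}H(\Xi_t)\one_{\mathcal D_f}(\Xi_t)\,dt=0,\qquad (z,y')\in\R^d,
\end{equation}
has exactly one solution $\hat y$ in $\mathcal M$. It is strictly increasing in $z$ and Lipschitz in $y'$.
\item[(ii)] The ceiling $b(y):=\sup\{x>0:y_d>\hat y(\ln x,y')\}$, with $\sup\emptyset=0$, is finite and continuous. The unique optimal control $\nu^*$ is determined by
\begin{equation}\label{opt}
X^{\nu^*}_t=\mathcal E_t\Big(x\wedge\min_{s\le t}\frac{b(Y_s)}{\mathcal E_s}\Big),\qquad \mathcal E_t:=e^{\int_0^t\beta(Y_s)ds}.
\end{equation}
\item[(iii)] If $C'$ is locally Lipschitz on $(0,\infty)$, then $\hat y$ is locally Lipschitz.
\item[(iv)] If $C\in C^\infty(0,\infty)$, then $\hat y\in C^\infty(\R^d)$. If also $C''>0$ on $(0,\infty)$, then $\partial_z\hat y>0$ and $b$ is $C^\infty$ on $\{b>0\}$.
\end{itemize}
\end{theorem}

\begin{remark}
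The equation in \cite{F} requires that
\[
\kappa e^z=G\big(e^zC'(e^z)\one_{\mathcal D_f}\big)+G\big(\kappa e^z(\rho-\beta)\one_{\mathcal D_f^c}\big)
\]
on the graph of $f$. For the discount rates allowed there, $G(\kappa e^z(\rho-\beta))=\kappa e^z$, so that equation is equivalent to \eqref{IE}. The form \eqref{IE} involves only the inaction region, and this is why it remains meaningful for small $\rho$.
\end{remark}

\section{Characterisation of the Optimal Policy}\label{char}

\subsection{The Auxiliary Optimal Stopping Problem}

Let $D_t:=e^{-\rho t}\mathcal E_t$ and $D_\infty:=0$. For stopping times $\tau$ with values in $[0,\infty]$, put
\[
\Phi(p,\tau):=\E_p\Big[\int_0^\tau D_tC'(e^{Z_t})\,dt+\kappa D_\tau\Big],\qquad U(p):=\inf_\tau\Phi(p,\tau).
\]
We also set $w:=e^z(\kappa-U)\ge0$, $\mathcal C:=\{w>0\}$, $\mathcal S:=\{w=0\}$ and $\tau^*:=\inf\{t\ge0:\Xi_t\in\mathcal S\}$.

Let $\sigma:=1\wedge\inf\{t:|\Xi_t-p|\ge1\}$. Since $\one_{\{\sigma\le\tau\}}\le|\Xi_{\tau\wedge\sigma}-p|^2+\tau\wedge\sigma$, Dynkin's formula gives, for every stopping time $\tau$,
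\begin{equation}\label{exit}
\PP_p(\sigma\le\tau)\le K\langle y\rangle\,\E_p[\tau\wedge\sigma].
\end{equation}

\begin{proposition}\label{OS}
One has $w(p)=\sup_\tau\E_p\int_0^\tau e^{-\rho t}H(\Xi_t)dt$. The function $w$ is continuous and tempered, and $\tau^*$ is optimal. Moreover, for some $L>0$,
\[
\{H>0\}\subset\mathcal C\subset\{z<\zeta(y)\},\qquad \zeta(y):=L\ln\langle y\rangle .
\]
\end{proposition}
\begin{proof}
\emph{Step 1.} For finite $T$, integration by parts yields
\[
e^z\Big[\int_0^TD_tC'(e^{Z_t})dt+\kappa D_T\Big]=\kappa e^z-\int_0^Te^{-\rho t}H(\Xi_t)dt .
\]
As $T\to\infty$, the right-hand side converges a.s.\ in $(-\infty,\infty]$, because $GH^+<\infty$. If $\int_0^\infty D_tC'(e^{Z_t})dt=\infty$, both sides tend to infinity. Otherwise $D_T$ has a limit, and $\int_0^\infty D_tdt<\infty$ because $e^s\le K(1+e^sC'(e^s))$. The limit is then zero. So the identity also holds for $T=\infty$, and the formula for $w$ follows. Stopping on leaving a small ball shows that $\{H>0\}\subset\mathcal C$.

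\emph{Step 2.} Fix $n\geq 1$ with $GH^+\le K\langle y\rangle^n$, and let $H_0(z,y):=H(z\wedge\zeta(y),y)$. Given $M>0$, Assumption \ref{ass}(ii) lets us choose $L$ so that $H_0\le-M\langle y\rangle^{n+1}$ on the unit ball around any $(z,y)$ with $z\ge\zeta(y)$. Since $H(\cdot,y)$ decreases once it is negative, $H\le H_0$ and $H_0^+=H^+$.

Let $w_0$ be the value of the stopping problem with $H_0$ in place of $H$. As $H_0$ is continuous and tempered, the process $H_0(\Xi)$ depends continuously on $p$ in $L^1(\PP\otimes e^{-\rho t}dt)$. Hence $w_0$ is continuous and tempered. If $z\ge\zeta(y)$, the strong Markov property gives
\[
\E_p\int_0^\tau e^{-\rho t}H_0(\Xi_t)dt\le-Me^{-\rho}\langle y\rangle^{n+1}\E_p[\tau\wedge\sigma]+K\langle y\rangle^n\PP_p(\sigma<\tau),
\]
with $K$ independent of $M$. By \eqref{exit} this is nonpositive for large $M$. So $w_0=0$ on $\{z\ge\zeta(y)\}$.

The reward process for $w_0$ is continuous on $[0,\infty]$ and has an integrable supremum norm. The first entry time into $\{w_0=0\}$ is therefore optimal for $w_0$; see \cite[Appendix D]{KS} and \cite[Chapter I]{PS}. Up to that time $H=H_0$. Since $w\le w_0$, we conclude that $w=w_0$.
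\end{proof}

The same theory gives, for bounded stopping times $\tau$,
\begin{equation}\label{DPP}
w(p)\ge\E_p\Big[\int_0^\tau e^{-\rho t}H_0(\Xi_t)dt+e^{-\rho\tau}w(\Xi_\tau)\Big],\quad\text{with equality if }\tau\le\tau^*.
\end{equation}
Also $U>0$, since the infimum is attained and $C'>0$ on $(0,\infty)$.

\subsection{The Free Boundary}

Moving the initial point from $(z,y)$ to $(z+\eps,y+\xi)$ has the effect
\begin{equation}\label{shift}
D_t\mapsto D_te^{-\xi\cdot\phi(t)},\qquad Z_t\mapsto Z_t+\eps-\xi\cdot\phi(t).
\end{equation}

\begin{proposition}\label{graph}
There is a real-valued function $\hat y\le\vartheta$ with $\mathcal C=\{y_d>\hat y(z,y')\}$. It is nondecreasing in $z$ and $k_0^{-2}$-Lipschitz in $y'$.
\end{proposition}
\begin{proof}
By \eqref{phi} and \eqref{shift}, $U$ is nondecreasing in $z$ and nonincreasing along every $\xi$ with $\xi_d\ge k_0^{-2}|\xi'|$. As $\{H>0\}\subset\mathcal C$, it only remains to prove that $(z,y-s\ee)\in\mathcal S$ for fixed $(z,y)$ and large $s$.

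Let $k_1:=C'(e^z)$ and $R^2:=\kappa d/k_1$. Choose $t_0>0$ with $c\cdot e^{-\Theta t}\ee\ge c\cdot\ee/2$ on $[0,t_0]$, and put $\sigma_0:=t_0\wedge\inf\{t:|W_t|=R\}$. Take $M$ with $\kappa M\ge k_1$ and $k_1\int_0^{t_0}e^{Mt}dt\ge\kappa+k_1t_0$.

The process $Y$ started at $y$ is bounded on $[0,\sigma_0]$ by a constant. So, for large $s$, the process started at $y-s\ee$ has $\beta(Y_t)\ge\rho+M$ on $[0,\sigma_0]$. There $D_t\ge e^{Mt}$ and $Z_t\ge z$. The pathwise cost of $\tau$ is then at least $\kappa+k_1\tau$ if $\tau\le\sigma_0$, at least $\kappa+k_1t_0$ if $\tau>\sigma_0=t_0$, and at least $k_1\sigma_0$ otherwise. In all three cases it is at least
\[
\kappa+k_1(\tau\wedge\sigma_0)-\kappa R^{-2}|W_{\tau\wedge\sigma_0}|^2,
\]
which has expectation $\kappa$.
\end{proof}

To control the dependence on $z$, let $\Delta_\eps(s):=C'(e^{s+\eps})-C'(e^s)>0$ and, for $R>0$,
\[
\omega(\eps):=\eps+\max_{|s|\le R}\Delta_\eps(s),\qquad \underline\omega(\eps):=\eps\wedge\min_{|s|\le R}\Delta_{\eps/2}(s).
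\]

\begin{proposition}\label{cone}
For each compact set there are $R,K,k>0$ such that, for $(z,y)$ in that set and all small $\eps>0$,
\begin{gather}
U(z+\eps,y)\le U(z,y)+K\omega(\eps),\label{c0}\\
U(z+\eps,y+K\omega(\eps)\ee)\le U(z,y),\qquad U(z-\eps,y-k\underline\omega(\eps)\ee)\le U(z,y).\label{c1}
\end{gather}
Consequently $\hat y$ is continuous, and strictly increasing in $z$. If $C'$ is locally Lipschitz on $(0,\infty)$, then $\hat y$ and $w$ are locally Lipschitz.
\end{proposition}
\begin{proof}
\emph{Step 1.} Let $\tau=\tau^*$ be the optimal time for $p=(z,y)$, put $T:=\E_p[\tau\wedge\sigma]\le1$, and consider the random measure
\[
\mu(dt):=\one_{\{t<\tau\}}D_tC'(e^{Z_t})\,dt+\kappa D_\tau\,\delta_\tau(dt).
\]
Given the past up to $\tau\wedge\sigma$, its expected mass on $[\tau\wedge\sigma,\infty)$ is $D_{\tau\wedge\sigma}U(\Xi_{\tau\wedge\sigma})$, which lies in $[k,K]$. We claim that
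\begin{equation}\label{mu}
kT\le\E_p\int(t\wedge1)\,\mu(dt)\le KT .
\end{equation}
The lower bound holds because $t\wedge1\ge\tau\wedge\sigma$ on $[\tau\wedge\sigma,\infty)$. For the upper bound, the integral is at most $K\tau$ on $\{\tau\le\sigma\}$. On $\{\sigma<\tau\}$ its conditional expectation at time $\sigma$ is at most $K$, and \eqref{exit} applies.

Next, $Z_t<\zeta(Y_t)$ for $t<\tau$. Splitting at $\sigma$ and using Lemma \ref{gauss} and \eqref{exit}, we obtain
\begin{equation}\label{loss}
\E_p\int_0^\tau D_t\Delta_\eps(Z_t)\,dt\le K\omega(\eps)\big(T+\PP_p(\sigma<\tau)\big)\le K\omega(\eps)T .
\end{equation}

\emph{Step 2.} We now use the same $\tau$ at shifted initial points. For $\eta\in[0,1]$, \eqref{shift}, \eqref{phi}, \eqref{mu} and \eqref{loss} give
\begin{align*}
U(z+\eps,y+\eta\ee)-U(p)&\le-\E_p\int(1-e^{-\eta\phi_d})\,d\mu+\E_p\int_0^\tau D_t\Delta_\eps(Z_t)dt\\
&\le\big(K\omega(\eps)-k\eta\big)T .
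\end{align*}
This proves \eqref{c0} and the first inequality in \eqref{c1}. If $0\le\eta\le k_0\eps/2$, then $\eta\phi_d\le\eps/2$, and so
\begin{align*}
U(z-\eps,y-\eta\ee)-U(p)&\le\E_p\int(e^{\eta\phi_d}-1)\,d\mu-\E_p\int_0^{\tau\wedge\sigma}D_t\Delta_{\eps/2}(Z_t-\tfrac\eps2)dt\\
&\le\big(K\eta-k\underline\omega(\eps)\big)T .
\end{align*}
This proves the second inequality.

\emph{Step 3.} By Proposition \ref{graph}, $\hat y$ is locally bounded. Applying \eqref{c1} just above its graph gives, locally uniformly,
\begin{equation}\label{slope}
k\underline\omega(\eps)\le\hat y(z+\eps,y')-\hat y(z,y')\le K\omega(\eps).
\end{equation}
The claims on $\hat y$ follow, since $\omega(0+)=0$, and $\omega(\eps)\le K\eps$ if $C'$ is locally Lipschitz. In that case $U$ is locally Lipschitz in $z$ by \eqref{c0}. It is also locally Lipschitz in $y$, because \eqref{shift} gives $U(z,y+\xi)\le e^{|\xi|/k_0}U(z+|\xi|/k_0,y)$.
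\end{proof}

\subsection{The Integral Equation}

Let $\mathbb L:=\frac12\tr(\Sigma\Sigma^\top D_y^2)+(a-\Theta y)\cdot\nabla_y+\beta(y)\partial_z$ be the generator of $\Xi$.

\begin{proposition}\label{repr}
One has $w=G(H\one_{\mathcal C})$. In particular, $(\mathbb L-\rho)w=-H\one_{\mathcal C}$ in the sense of distributions.
\end{proposition}
\begin{proof}
Let $\psi_h(p):=h^{-1}\big(w(p)-e^{-\rho h}\E_pw(\Xi_h)\big)$. By \eqref{DPP},
\[
\E_p\int_0^he^{-\rho t}H_0(\Xi_t)dt\le h\psi_h(p)=\E_p\Big[\int_0^{h\wedge\tau^*}e^{-\rho t}H_0(\Xi_t)dt-e^{-\rho h}w(\Xi_h)\one_{\{\tau^*\le h\}}\Big].
\]
So the $\psi_h$ are tempered uniformly in $h$. The probability of leaving a given ball around $p$ by time $h$ is $o(h^2)$. By the Cauchy--Schwarz inequality, as $h\downarrow0$ we get $\psi_h\to H$ on $\mathcal C$ and $\psi_h\to0$ in the interior of $\mathcal S$. The set $\partial\mathcal C$ is a continuous graph, hence Lebesgue null. Dominated convergence gives $G\psi_h\to G(H\one_{\mathcal C})$. On the other hand, $G\psi_h(p)=h^{-1}\E_p\int_0^he^{-\rho t}w(\Xi_t)dt\to w(p)$.
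\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i) and (iii)]
Propositions \ref{graph}, \ref{cone} and \ref{repr} show that $\hat y$ belongs to $\mathcal M$, solves \eqref{IE}, and has the stated properties. Let $f\in\mathcal M$ be any solution, and put $w_f:=G(H\one_{\mathcal D_f})$.

\emph{Step 1.} Let $\tau_f$ be the hitting time of the graph of $f$, where $w_f$ vanishes. By the strong Markov property, $w_f=0$ outside $\mathcal D_f$, and $w_f(p)=\E_p\int_0^{\tau_f}e^{-\rho t}H(\Xi_t)dt$ for $p\in\mathcal D_f$. Hence $w_f\le w$ everywhere.

\emph{Step 2.} Suppose that $f<\hat y$ somewhere. Then a point $p$ of the graph of $f$ is the centre of a closed ball contained in $\{y_d<\hat y\}$. On that ball $H<0$ and $w_f\le w=0$. If $\tau$ is the exit time from the ball, then
\[
0=w_f(p)\le\E_p\int_0^\tau e^{-\rho t}H(\Xi_t)\one_{\mathcal D_f}(\Xi_t)\,dt .
\]
The law of $Y$ has full support among continuous paths starting at $y$. So, with positive probability, $Y$ moves by half the radius in the direction $\ee$ in a very short time, while the other coordinates of $\Xi$ hardly change. On this event $\Xi$ enters the open set $\mathcal D_f$ before $\tau$. The right-hand side is thus negative, a contradiction. Hence $f\ge\hat y$.

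\emph{Step 3.} Now $0\le w-w_f=G(H\one_{\mathcal C\setminus\mathcal D_f})$. Since $f\le\vartheta$, the integrand is nonpositive, and it is negative on the open set $\{\hat y<y_d<f\}$. The transition density is positive, so this set is empty and $f=\hat y$.
\end{proof}

\subsection{The Optimal Control}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
We have $\mathcal C=\{e^z<b(y)\}$ and $b\le e^\zeta$. As $\hat y$ is continuous and strictly increasing in $z$, for every $x>0$ the sets
\[
\{b>x\}=\{y_d>\hat y(\ln x,y')\},\qquad \{b<x\}=\{y_d<\hat y(\ln x,y')\}
\]
are open. So $b$ is continuous.

For admissible $\nu$, write $X^\nu=\mathcal E\chi$ with $\chi_t:=x-\int_{[0,t]}\mathcal E_s^{-1}d\nu_s$. For $\alpha\in(0,x)$, let $\tau_\alpha:=\inf\{t:\chi_t\le\alpha\}$. Then $t<\tau_\alpha$ if and only if $\alpha<\chi_t$, and therefore
\[
C(X^\nu_t)=\int_0^x\mathcal E_tC'(\alpha\mathcal E_t)\one_{\{t<\tau_\alpha\}}d\alpha,\qquad \int_{[0,\infty)}e^{-\rho t}d\nu_t=\int_0^xD_{\tau_\alpha}d\alpha .
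\]
All terms are nonnegative, so Tonelli's theorem gives
\[
\mathcal J_{x,y}(\nu)=\int_0^x\Phi\big((\ln\alpha,y),\tau_\alpha\big)d\alpha\ge\int_0^xU(\ln\alpha,y)\,d\alpha .
\]
For the admissible control \eqref{opt}, $\tau_\alpha=\inf\{t:\alpha\mathcal E_t\ge b(Y_t)\}$. This is the optimal stopping time from $(\ln\alpha,y)$, so equality holds. The minimal cost is at most $\kappa x$, and strict convexity of $C$ gives uniqueness.
\end{proof}

\section{Smoothness of the Free Boundary}\label{smooth}

\subsection{The Kolmogorov Obstacle Problem}\label{kolm}

This subsection is independent of the debt model and has its own notation. Write $q=(t,x,v)\in\R\times\R^d\times\R^d$, and also $q=(q',v_d)$. On an open set, consider
\[
\K:=\tr(AD_v^2)+B\cdot\nabla_v-\gamma-\partial_t-v\cdot\nabla_x
\]
and continuous distributional solutions of
\begin{equation}\label{obst}
u\ge0,\qquad \K u=f\one_{\{u>0\}} .
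\end{equation}
The data $\dd=(A,B,\gamma,f)$ are smooth functions of $q$, with $A$ symmetric and positive definite, $\gamma\ge0$ and $f>0$. The model data are $\dd_0=(I,0,0,1)$, with operator $\K_0$. The form of \eqref{obst} is preserved by the translations and dilations
\[
q_0\circ q:=(t_0+t,\,x_0+x+tv_0,\,v_0+v),\qquad \delta_rq:=(r^2t,r^3x,rv).
\]
In particular, $u_r:=r^{-2}u(\delta_r\,\cdot)$ solves \eqref{obst} with data $\dd_r:=(A,rB,r^2\gamma,f)(\delta_r\,\cdot)$. Put $\|q\|:=\max\{|t|^{1/2},|x|^{1/3},|v|\}$ and $Q_r:=\{\|q\|<r\}$.

A point $q_0\in\partial\{u>0\}$ is \emph{regular} if, for some vector $\nn\neq0$ and some sequence $r_j\downarrow0$,
\begin{equation}\label{reg}
r_j^{-2}u(q_0\circ\delta_{r_j}q)\to\frac{f(q_0)}{2\,\nn\cdot A(q_0)\nn}\,(\nn\cdot v)_+^2\qquad\text{locally uniformly.}
\end{equation}

\begin{theorem}\label{local}
Near a regular point, $\partial\{u>0\}$ is a $C^\infty$ hypersurface. All its points are regular, and its normal has a nonzero $v$-component.
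\end{theorem}

We use three known facts about $\K$.
\begin{itemize}
\item[(F1)] If $\K\psi$ is smooth, then so is $\psi$ \cite{H}.
\item[(F2)] On compact subsets of its domain, a H\"older norm of a smooth function $\psi$ is bounded by $K(\sup|\psi|+\sup|\K\psi|)$. The exponent and the constant depend only on the sets, the ellipticity of $A$, and bounds for $A$, $\nabla_vA$, $B$ and $\gamma$ \cite{GIMV}.
\item[(F3)] Let $\psi$ be continuous on the closure of a bounded open set, with $\psi\le0$ on the boundary. If $\K\psi\ge k>0$ in the sense of distributions on $\{\psi>0\}$, then $\psi\le0$. Indeed, the coefficients and $A^{1/2}$ are smooth, so continuous distributional subsolutions are viscosity subsolutions \cite{I}. At a positive maximum this would give $-\gamma\psi\ge k$.
\end{itemize}

Fix an integer $N\ge2$. Until the proof of Theorem \ref{local}, constants and the meaning of ``small'' depend only on $N$ and $d$. Degrees of polynomials are weighted: $t$, $x_i$ and $v_i$ have degrees $2$, $3$ and $1$. Let $\mathcal P$ be the space of polynomials in $q'$ of degree at most $N-1$, and let $|g|$ be the sum of the absolute values of the coefficients of $g\in\mathcal P$. Let $\|\dd\|$ be the norm of $\dd-\dd_0$ in $C^M(Q_3)$, with $M=M(N)$ sufficiently large.

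We first construct an approximate solution with free boundary $\{v_d=g(q')\}$.

\begin{lemma}\label{approx}
Let $g\in\mathcal P$, let $\|\dd\|+|g|$ be small, and put $s:=v_d-g(q')$. There is a unique function $P=\sum_{j=2}^{N+1}a_j(q')s^j$ with smooth coefficients such that $\K P-f=O(s^N)$. Set $\bar u[\dd,g]:=P\one_{\{s>0\}}$.
\begin{itemize}
\item[(a)] In $Q_1$ one has $P\ge s^2/4$ and $|\K P-f|\le K(\|\dd\|+|g|^2)|s|^N$.
\item[(b)] For $h\in\mathcal P$ there is a unique polynomial $T_h$ with $\K_0T_h=0$ and with $T_h=0$, $\partial_{v_d}T_h=-h$ on $\{v_d=0\}$. As $\|\dd\|+|g|+\eps\to0$,
\[
\eps^{-1}\big(\bar u[\dd,g+\eps h]-\bar u[\dd,g]\big)\to T_h\one_{\{v_d>0\}}\qquad\text{uniformly in }Q_1 .
\]
\end{itemize}
\end{lemma}
\begin{proof}
\emph{Step 1.} In the coordinates $(q',s)$, the operator $\K$ is $\alpha\,\partial_s^2$ plus terms with at most one $s$-derivative, where $\alpha:=\nabla_vs\cdot A\nabla_vs$ is close to $1$. The Taylor coefficient of $s^{j-2}$ in $\K P$ is thus $j(j-1)\alpha(q',0)a_j$ plus terms involving only $a_2,\dots,a_{j-1}$ and their derivatives. This determines $a_2,\dots,a_{N+1}$ in turn. Each is a polynomial in $1/\alpha(q',0)$ and in finitely many derivatives of $g$ and of the data on $\{s=0\}$.

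Write $P=s^2S$ and, by Taylor's formula, $\K P-f=s^N\mathcal R$. Then $S$ and $\mathcal R$ are smooth in $(g,q)$. If $M$ is large, they and their first derivatives in $g$ are Lipschitz functions of $\dd\in C^M(Q_3)$, uniformly on $Q_1$. At $(\dd_0,0)$ we have $S=1/2$ and $\mathcal R=0$. In particular $P\ge s^2/4$.

\emph{Step 2.} Write $\K_0=\partial_{v_d}^2+\K_0'-v_d\partial_{x_d}$. For $T=\sum_jb_j(q')v_d^j$, the equation $\K_0T=0$ reads
\begin{equation}\label{rec}
(j+2)(j+1)b_{j+2}=\partial_{x_d}b_{j-1}-\K_0'b_j,\qquad j\ge0,\quad b_{-1}:=0 .
\end{equation}
Starting from $b_0=0$ and $b_1=-h$, we get $\deg b_j\le N-j$. So the recursion terminates and defines $T_h$.

Let a dot denote the derivative in $g$, in the direction $h$, at $(\dd_0,0)$. Then $\dot P=-hv_d+\sum_{j=2}^{N+1}\dot a_jv_d^j$ and $\K_0\dot P=v_d^N\dot{\mathcal R}$. The coefficients of $\dot P$ therefore satisfy \eqref{rec} for $j\le N-1$. Hence $\dot P=T_h$ and $\dot{\mathcal R}=0$. The second identity gives $|\mathcal R|\le K(\|\dd\|+|g|^2)$, which completes (a). The first gives (b), because $\bar u=s_+^2S$ is differentiable in $g$, with a derivative that is continuous in $(\dd,g)$, uniformly on $Q_1$.
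\end{proof}

By uniqueness, the construction commutes with dilations:
\begin{equation}\label{cov}
(\bar u[\dd,g])_r=\bar u[\dd_r,g^r],\qquad g^r:=r^{-1}g(\delta_r\,\cdot).
\end{equation}
Moreover $\bar u$ is $C^{1,1}$, so $\K\bar u=(\K P)\one_{\{s>0\}}$. Now $u>\bar u$ implies $u>0$, and $\bar u>u$ implies $s>0$. Every solution $u$ of \eqref{obst} therefore satisfies
\begin{equation}\label{kato}
\K\big(\pm(u-\bar u)\big)\ge-|\K P-f|\qquad\text{on }\{\pm(u-\bar u)>0\}.
\end{equation}

\begin{lemma}\label{locate}
There is $K_0$ with the following property. If $\|\dd\|+|g|+\eps$ is small and a solution $u$ satisfies $|u-\bar u[\dd,g]|\le\eps$ in $Q_1$, then in $Q_{3/4}$
\[
u>0\ \text{ where }s\ge K_0\sqrt\eps,\qquad u=0\ \text{ where }s\le-K_0\sqrt\eps .
\]
\end{lemma}
\begin{proof}
The first claim follows from $P\ge s^2/4$ if $K_0>2$. Let $s(q_1)\le-K_0\sqrt\eps$. Since $|\nabla s|\le2$, we have $u\le\eps$ on the Euclidean ball of radius $K_0\sqrt\eps/2$ around $q_1$. For a small constant $\eta>0$, the function $\psi:=u-\eta|q-q_1|^2$ satisfies $\K\psi\ge1/4$ on $\{\psi>0\}$. It is nonpositive on the boundary of the ball if $\eta K_0^2\ge4$. Then (F3) gives $u(q_1)=0$.
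\end{proof}

The main step is an improvement of flatness of order $N$.

\begin{lemma}\label{improve}
There are $\lambda\in(0,\frac12)$, $K_1>0$ and $\eps_*>0$ with the following property. Suppose that $\|\dd\|,|g|,\eps\le\eps_*$, that $u$ solves \eqref{obst}, and that
\[
|u-\bar u[\dd,g]|\le\eps,\qquad|\K P-f|\le\eps_*\eps\qquad\text{in }Q_1 .
\]
Then $|u-\bar u[\dd,g+\eps h]|\le\lambda^{N+1/2}\eps$ in $Q_\lambda$ for some $h\in\mathcal P$ with $|h|\le K_1$.
\end{lemma}
\begin{proof}
\emph{Step 1.} Let $\psi$ be any solution of the model Dirichlet problem in Lemma \ref{dirichlet}, and let $T$ be its Taylor polynomial of weighted degree $N$ at the origin. It vanishes on $\{v_d=0\}$. Also $\K_0T=0$, because $\K_0$ lowers the degree of homogeneous polynomials by exactly two. So $T=T_h$ for some $h\in\mathcal P$. By Lemma \ref{dirichlet}, $|h|\le K_1$ and $|\psi-T_h|\le K\lambda^{N+1}$ on $Q_\lambda\cap\{v_d\ge0\}$, with $K_1$ and $K$ independent of $\psi$. Fix $\lambda$ so that $K\lambda^{N+1}\le\frac12\lambda^{N+1/2}$.

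\emph{Step 2.} Suppose that the claim fails for $\eps_*=1/j$, with counterexamples $u_j,\dd_j,g_j,\eps_j$. Let $\psi_j:=(u_j-\bar u[\dd_j,g_j])/\eps_j$, so that $|\psi_j|\le1$. Let $\eta_j:=|g_j|+K_0\sqrt{\eps_j}\to0$. By Lemma \ref{locate}, in $Q_{3/4}$ we have
\[
\psi_j=0\ \text{ for }v_d\le-\eta_j,\qquad \K_j\psi_j=(f_j-\K_jP_j)/\eps_j\ \text{ for }v_d>\eta_j .
\]
The last right-hand side is smooth and bounded by $1/j$. By \eqref{kato} and Lemma \ref{barrier}, on each compact subset of $Q_{3/4}$ we have $|\psi_j|\le K(v_d+\eta_j)_+$ for large $j$. By (F1) and (F2), the $\psi_j$ are equicontinuous on compact subsets of $Q_{3/4}\cap\{v_d>0\}$.

A subsequence therefore converges locally uniformly in $Q_{3/4}$. The limit $\psi$ vanishes for $v_d\le0$ and solves $\K_0\psi=0$ for $v_d>0$. Take $h$ from Step 1. By Lemma \ref{approx}(b),
\[
\eps_j^{-1}\big(u_j-\bar u[\dd_j,g_j+\eps_jh]\big)\to\psi-T_h\one_{\{v_d>0\}}\qquad\text{uniformly in }Q_\lambda .
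\]
The limit is bounded by $\frac12\lambda^{N+1/2}$, which is a contradiction for large $j$.
\end{proof}

\begin{proposition}\label{expand}
There is $\bar\eps>0$ with the following property. Let $u$ solve \eqref{obst}, with $0\in\partial\{u>0\}$, $\|\dd\|\le\bar\eps^2$, and $|u-\frac12(v_d)_+^2|\le\bar\eps/2$ in $Q_1$. Then $0$ is regular. Moreover, there is $g\in\mathcal P$ with $g(0)=0$ and $|g|\le1$ such that, in $Q_{1/2}$,
\begin{equation}\label{trap}
u>0\ \text{ if }v_d-g(q')>\tfrac12\|q\|^{N/2},\qquad u=0\ \text{ if }v_d-g(q')<-\tfrac12\|q\|^{N/2}.
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1.} Put $r_l:=\lambda^l$ and $\eps_l:=\bar\eps\,r_l^{N-3/2}$. We construct $g_l\in\mathcal P$ such that, with $r=r_l$,
\begin{equation}\label{ind}
|u_r-\bar u[\dd_r,g_l^r]|\le\eps_l\ \text{ in }Q_1,\qquad|g_l|\le K\bar\eps,\qquad|g_l^r|\le K\sqrt{\bar\eps}.
\end{equation}
For $l=0$ take $g_0=0$, noting that $|\bar u[\dd,0]-\frac12(v_d)_+^2|\le K\bar\eps^2$.

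Assume \eqref{ind} for $l$. Then $|v_d-g_l|\le2r$ in $Q_r$. Apply Lemma \ref{approx}(a) to $(\dd,g_l)$ and rescale. The error $|\K P-f|$ for $(\dd_r,g_l^r)$ is at most $K\bar\eps^2r^N\le\eps_*\eps_l$ in $Q_1$, if $\bar\eps$ is small. Also $\|\dd_r\|\le\|\dd\|$. So Lemma \ref{improve} and \eqref{cov} give $g_{l+1}$ that satisfies the first bound in \eqref{ind} at level $l+1$, with
\begin{equation}\label{incr}
|(g_{l+1}-g_l)^r|\le K_1\eps_l .
\end{equation}
The map $g\mapsto g^r$ multiplies coefficients of degree $i$ by $r^{i-1}$. Hence $|g_{l+1}-g_l|\le K_1\eps_lr^{2-N}=K_1\bar\eps r^{1/2}$. Summing gives the second bound in \eqref{ind}, with a constant independent of $l$.

Since $0$ is a free boundary point, Lemma \ref{locate} gives $|g_l(0)|\le K_0r\sqrt{\eps_l}$. Thus
\[
|g_{l+1}(0)|/r_{l+1}\le\lambda^{-1}\big(K_0\sqrt{\eps_l}+K_1\eps_l\big).
\]
Rescaling does not increase the other coefficients, so the third bound follows, again uniformly in $l$.

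\emph{Step 2.} The $g_l$ converge to some $g$ with $g(0)=0$ and $|g|\le K\bar\eps$. Summing \eqref{incr} degree by degree gives $|g(q')-g_l(q')|\le K\bar\eps\,r_l^{N-1/2}$ in $Q_{r_l}$. By Lemma \ref{locate}, in $Q_{3r_l/4}$ we have $u>0$ above, and $u=0$ below, the strip
\[
|v_d-g_l(q')|\le K_0\sqrt{\bar\eps}\,r_l^{N/2+1/4}.
\]
Choosing $l$ with $\frac34r_{l+1}\le\|q\|<\frac34r_l$ proves \eqref{trap}, if $\bar\eps$ is small.

Finally, $g_l^{r_l}$ tends to the degree one part of $g$, which is linear in $v'$, and $\dd_{r_l}\to(A(0),0,0,f(0))$. For these limits $\bar u$ is a half-space solution as in \eqref{reg}. By \eqref{ind}, $u_{r_l}$ converges to it in $Q_1$. By homogeneity it then converges in every $Q_{\lambda^{-i}}$. So $0$ is regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
\emph{Step 1.} Translate the regular point to the origin. Dividing by $f(0)$ and applying the same linear map to $x$ and $v$, we may assume that $A(0)=I$, $f(0)=1$, and that the limit in \eqref{reg} is $\frac12(v_d)_+^2$. Fix $N$ and rescale by $r_j$ with $j$ large. Proposition \ref{expand} then applies to $u(q_1\circ\cdot)$ for all free boundary points $q_1$ in a neighbourhood of $0$.

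Fix a small $\eta>0$. By \eqref{trap} at the origin, $u(q',\eta)>0=u(q',-\eta)$ for $q'$ near $0$. The segment joining these two points thus contains a free boundary point $q_1$. By \eqref{trap} at $q_1$, on this segment $u$ is positive above $q_1$ and zero below it. So $q_1$ is unique, and the free boundary is locally a graph $v_d=\varphi(q')$.

\emph{Step 2.} Let $q_1,q_2$ be points of this graph. Let $g$ be the polynomial associated with $q_1$, and put
\[
q:=q_1^{-1}\circ q_2=\big(t_2-t_1,\ x_2-x_1-(t_2-t_1)v_1,\ v_2-v_1\big).
\]
By \eqref{trap}, $|v_d-g(q')|\le\frac12\|q\|^{N/2}\le\frac12\|q\|$. Since $|g(q')|\le\|(q',0)\|$, it follows that $\|q\|\le4\|(q',0)\|\le K|q_2'-q_1'|^{1/3}$. Therefore
\[
|\varphi(q_2')-\varphi(q_1')-g(q')|\le K|q_2'-q_1'|^{N/6}.
\]
For fixed $q_1$, the vector $q'$ is an affine function of $q_2'$. Thus, at every point, $\varphi$ is approximated to Euclidean order $N/6$ by a polynomial, with uniform bounds on its degree, its coefficients and the error. By Campanato's characterisation of H\"older spaces \cite{Cam}, $\varphi\in C^i$ for every integer $i<N/6$.

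\emph{Step 3.} Step 1 with $N=2$ gives a fixed neighbourhood in which all free boundary points are regular. Steps 1 and 2 apply at each of these points with every $N$, and the theorem follows.
\end{proof}

\subsection{Application to the Debt Ceiling}

\begin{proof}[Proof of Theorem \ref{main}(iv)]
Let $A:=\frac12\Sigma\Sigma^\top$ and fix $p_0=(z_0,y_0)\in\partial\mathcal C$.

\emph{Step 1: $w$ is $C^1$.} By Proposition \ref{cone}, $w$ is locally Lipschitz. By Proposition \ref{repr} and H\"ormander's theorem, it is smooth in $\mathcal C$, and
\begin{equation}\label{slice}
\tr(AD_y^2w)=F\one_{\mathcal C},\qquad F:=\rho w-H-(a-\Theta y)\cdot\nabla_yw-\beta w_z\in L^\infty_{\rm loc}.
\end{equation}
The sections $w(z,\cdot)$ are thus bounded in $W^{2,s}_{\rm loc}$ for all $s<\infty$, locally uniformly in $z$. This holds first for almost every $z$, and then for all $z$ by continuity. Hence $\nabla_yw$ is jointly continuous. It vanishes on $\mathcal S$, where $w$ is minimal.

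By \eqref{c1}, $0\le U_z\le-KU_{y_d}$ on bounded subsets of $\mathcal C$. So $|w_z|\le w+K|\nabla_yw|$, which tends to zero at $\partial\mathcal C$. It follows that $w\in C^1$, that $F$ is continuous with $F(p_0)=-H(p_0)$, and that \eqref{slice} holds in every section.

\emph{Step 2: $H(p_0)<0$.} We know that $H(p_0)\le0$; suppose that $H(p_0)=0$. The set $\{H>0\}\subset\mathcal C$ is the epigraph of the smooth function $\vartheta$. Choose a ball $\mathbb B$ in it, with centre $p_1=(z_1,y_1)$ and radius $R$, that touches its boundary only at $p_0$. Then $y_1\neq y_0$. So, for large $\alpha$, the function $\psi:=e^{-\alpha|p-p_1|^2}-e^{-\alpha R^2}$ satisfies $(\mathbb L-\rho)\psi>0$ in a small ball $\mathbb B'$ around $p_0$. For small $\eta>0$ we have $w\ge\eta\psi$ on $\partial(\mathbb B\cap\mathbb B')$. Since $(\mathbb L-\rho)w=-H<0$ in $\mathbb B$, the same inequality holds in $\mathbb B\cap\mathbb B'$. This contradicts $\nabla w(p_0)=0$.

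\emph{Step 3: a half-space blow-up.} Near $y_0$, the section $w(z_0,\cdot)$ solves an elliptic obstacle problem with a positive continuous right-hand side, and $y_0$ is a free boundary point. The quadratic growth and nondegeneracy estimates for this problem apply; see \cite{Caf,PSU}. So a subsequence of $r^{-2}w(z_0,y_0+rv)$ converges locally uniformly, as $r\downarrow0$, to a solution $\tilde w\ge0$ of
\[
\tr(AD^2\tilde w)=F(p_0)\one_{\{\tilde w>0\}},\qquad 0\in\partial\{\tilde w>0\}.
\]
By Proposition \ref{graph}, $\tilde w$ vanishes on the cone $\{v_d\le-k_0^{-2}|v'|\}$. Caffarelli's theorem \cite{Caf} says that a blow-up of $\tilde w$ at $0$ is either a half-space solution or a nonzero quadratic polynomial. The cone excludes the latter. A diagonal argument gives $r_j\downarrow0$ and $\nn\ne0$ with
\begin{equation}\label{bu}
r_j^{-2}w(z_0,y_0+r_jv)\to\frac{F(p_0)}{2\,\nn\cdot A\nn}(\nn\cdot v)_+^2\qquad\text{locally uniformly.}
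\end{equation}

\emph{Step 4: conclusion.} Define
\[
u(t,x,v):=w\big(z_0-\beta(y_0)t+c\cdot x,\ y_0+v\big).
\]
Then $-(\partial_t+v\cdot\nabla_x)u=\beta(y_0+v)w_z$. So, near the origin, $u$ solves \eqref{obst} with $B=a-\Theta(y_0+v)$, $\gamma=\rho$ and $f=-H>0$. This is true whether or not $\beta(y_0)=0$.

Under $\delta_r$ the first argument of $w$ is $z_0+O(r^2)$, and $w_z$ tends to zero at $p_0$. Hence \eqref{bu} implies \eqref{reg}, and Theorem \ref{local} applies. The free boundary of $u$ is the preimage of $\partial\mathcal C$ under an affine surjection. So $\partial\mathcal C$ is a smooth hypersurface near $p_0$. It is also the graph of the locally Lipschitz function $\hat y$, so $\ee$ is not tangent to it and $\hat y$ is smooth.

If $C''>0$, then $\underline\omega(\eps)\ge k\eps$, and \eqref{slope} gives $\partial_z\hat y>0$. On $\{b>0\}$ we have $\hat y(\ln b(y),y')=y_d$, so $b$ is smooth there by the implicit function theorem.
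\end{proof}

\section{Economic Conclusions and Related Problems}\label{concl}

\subsection{Some Economic Conclusions}

Theorem \ref{main} has the following implications.
\begin{itemize}
\item[(i)] A ceiling policy is optimal however small the positive discount rate is.
\item[(ii)] The ceiling is continuous, so a lump-sum reduction can occur only at time zero.
\item[(iii)] Inflation, the nominal rate and GDP growth may follow any stable, nondegenerate three-dimensional Ornstein--Uhlenbeck process. Before rotation, this corresponds to $m=0$ and $c=(1,-1,1)$. Where it is positive, the ceiling increases strictly in the direction $\ee$ of Lemma \ref{direction}, which depends only on $\Theta$ and $c$.
\end{itemize}

\subsection{Related Problems}

Theorem \ref{local} answers the question raised in \cite{JKO}. After a change of sign in the time and transport variables, their operator has the form $\K$. Under their cone condition they show that the free boundary is a Lipschitz graph whose points satisfy \eqref{reg}. That graph is therefore $C^\infty$. This includes their application to the American fixed-strike Asian option.

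In \cite{B,N}, regular points are defined by blow-ups in the past only. Our theorem covers these as well.

\begin{corollary}\label{past}
Let $\dd=\dd_0$. The conclusion of Theorem \ref{local} holds at every interior free boundary point at which \eqref{reg} holds on $\{t\le0\}$.
\end{corollary}
\begin{proof}
Take $|\nn|=1$, and let $\psi_j$ be the difference of the two sides of \eqref{reg}. By \cite[Theorem 1.1]{B}, $\partial_tu$, $\nabla_xu$ and $D_v^2u$ are locally bounded. So there is $K$ such that $|\psi_j|\le K(|t|+|x|+|v|^2)$ on any bounded set, for large $j$. As in \eqref{kato}, $\K_0(\pm\psi_j)\ge0$ on $\{\pm\psi_j>0\}$.

For $T,\eta>0$, let $\Psi:=\eta e^{Lt}(1+|x|^2+|v|^2)^2/(T-t)$, with $L$ so large that $\K_0\Psi\le-\Psi$. Consider the set $\{0<t<T',\ |x|^2+|v|^2<R^2\}$. Taking first $R$ large, then $T'$ close to $T$, and then $j$ large, we have $|\psi_j|\le\Psi$ on its boundary. By (F3), the same holds inside. Since $\eta$ and $T$ are arbitrary, \eqref{reg} also holds for $t\geq 0$.
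\end{proof}

One cannot replace $C^\infty$ by analyticity in Theorem \ref{local}, even for the model data. Let $u(t,v)$ solve $u_{vv}-u_t=\one_{\{u>0\}}$ for $|v|<1$, with $u=\frac12v_+^2$ for $t\le0$, $u(t,-1)=0$ and $u(t,1)=\frac12+t_+$. By comparison, $u\geq\frac12v_+^2$. Since $u$ is $C^1$ in $v$, Hopf's lemma applied to the difference in $\{v>0\}$ gives $u(t,0)>0$ for $t>0$. Corollary \ref{past} applies at the origin, so the free boundary is smooth there. It is not analytic, because it equals $\{v=0\}$ for $t\le0$ and not for $t>0$.

We do not know whether the debt ceiling itself is analytic when $C$ is, or whether the bound $f\le\vartheta$ can be removed from the uniqueness class. We have also not treated the regime switching proposed in \cite[Remark 4.1]{F}.

\appendix
\section{Auxiliary Results}\label{app}

\begin{lemma}\label{gauss}
For each compact set there are $R$ and $K$ such that, for $p$ in that set and $\eps\in(0,1]$,
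\[
\E_p\int_0^\infty e^{-\rho t+Z_t}\Delta_\eps(Z_t)\one_{\{Z_t\le\zeta(Y_t)\}}dt\le K\omega(\eps).
\]
\end{lemma}
\begin{proof}
Since $C'$ is nonnegative and increasing,
\begin{equation}\label{tele}
\int_{-\infty}^s\Delta_\eps(r)\,dr\le\eps\,C'(e^{s+1}).
\end{equation}
For $t\ge1$, conditioning also on the past up to $t-1$ shows that $\Var(Z_t\mid Y_t)\ge\Var(Z_1\mid Y_1)>0$. So the conditional density of $Z_t$ given $Y_t$ is uniformly bounded. By \eqref{tele}, the expected integrand at time $t$ is at most
\[
K\eps e^{-\rho t}\,\E_p\big[e^{\zeta(Y_t)}C'(e^{\zeta(Y_t)+1})\big]\le K\eps e^{-\rho t}.
\]
For $t\le1$, choose $R\ge1$ with $|\E_pZ_t|\le R/2$. The variance of $Z_t$ is bounded, so its density is at most $Ke^{-kr^2}$ at points $|r|\ge R$. Applying \eqref{tele} on unit intervals and summing, we find that $\{|Z_t|\ge R\}$ contributes at most $K\eps$. The event $\{|Z_t|<R\}$ contributes at most $e^R\omega(\eps)$.
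\end{proof}

The remaining lemmas use the notation of Section \ref{kolm}.

\begin{lemma}\label{barrier}
Let $\|\dd\|$ be small, $\varrho\le\frac14$, and $\mathcal O:=\{|q'-q_1'|<\varrho,\ 0<v_d-h<\varrho\}\subset Q_1$, where $h\in\R$. Suppose that $\psi\in C(\overline{\mathcal O})$ satisfies $\psi\le1$, $\psi\le0$ on $\{v_d=h\}$, and $\K\psi\ge-1$ on $\{\psi>0\}$. Then $\psi(q_1',v_d)\le K\varrho^{-2}(v_d-h)$.
\end{lemma}
\begin{proof}
Let $s:=v_d-h$ and $\Psi:=s-s^2+\eta|q'-q_1'|^2$. For a small constant $\eta$ we have $\K\Psi\le-1$. Also $2\eta^{-1}\varrho^{-2}\Psi\ge\psi$ on $\partial\mathcal O$. Now apply (F3).
\end{proof}

The last lemma is a special case of the regularity theory at non-characteristic boundaries (cf.\ \cite{D}). We include a short proof.

\begin{lemma}\label{dirichlet}
Write $Q_r^+:=Q_r\cap\{v_d\ge0\}$. Let $\psi\in C(Q_{3/4}^+)$ satisfy $|\psi|\le1$, $\K_0\psi=0$ for $v_d>0$, and $\psi=0$ for $v_d=0$. Then $\psi\in C^\infty(Q_{1/2}^+)$, and each derivative is bounded by a constant depending only on its order and on $d$.
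\end{lemma}
\begin{proof}
All estimates below hold on smaller cylinders $Q_r^+$. Lemma \ref{barrier} gives $|\psi|\le Kv_d$. By (F1) and the closed graph theorem, solutions of $\K_0\tilde\psi=0$ in $Q_1$ satisfy $|\nabla\tilde\psi(0)|\le K\sup|\tilde\psi|$. Translating and dilating, we get $|\nabla\psi|\le Kv_d^{-3}$.

Consider two points at a small Euclidean distance $\ell$. If both have $v_d\ge\ell^{1/4}$ we use the gradient bound, and otherwise the bound on $|\psi|$. This gives
\[
\|\psi\|_{C^{1/4}(Q_r^+)}\le K_{r,R}\sup_{Q_R^+}|\psi|,\qquad r<R\le\tfrac34 .
\]
Ordinary translations in $(t,x)$ preserve the equation and the boundary condition. Iterating the last estimate, the $j$-th differences of $\psi$ with a step of length $\ell$ in $(t,x)$ are $O(\ell^{j/4})$, for every $j$. By the finite difference characterisation of H\"older--Zygmund spaces, $\psi$ is smooth in $(t,x)$, with bounds uniform in $v$.

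Each derivative $\partial^\alpha_{t,x}\psi$ is a locally uniform limit of difference quotients. It therefore solves the same problem and is bounded in $C^{1/4}$. For fixed $(t,x)$,
\[
\Delta_v\partial^\alpha_{t,x}\psi=(\partial_t+v\cdot\nabla_x)\partial^\alpha_{t,x}\psi,
\]
with zero boundary values. By the boundary Schauder estimates for the Laplacian and induction on $i$, all $\partial^\alpha_{t,x}\psi$ are bounded in $C^{2i+1/4}$ as functions of $v$. So all mixed derivatives of $\psi$ are bounded.
\end{proof}

\end{document}
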